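\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb, amsfonts, hyperref}

\renewcommand{\sl}{\mathfrak{sl}}
\newcommand{\asl}{\widehat{\sl}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ag}{\widehat{\fg}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\hotimes}{\widehat{\otimes}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\vp}{\varphi}

\theoremstyle{definition}
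\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Traces of intertwiners and elliptic hypergeometric integrals]{Traces of intertwiners for quantum affine algebras of arbitrary type and elliptic hypergeometric integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the traces of intertwiners for any untwisted quantum affine algebra, valued in any finite-dimensional module, are elliptic hypergeometric integrals of Felder-Varchenko type, up to explicit infinite products of dynamical Weyl group operators. An integral representation in this generality was predicted by Etingof-Schiffmann-Varchenko, and Sun obtained one for the three-dimensional representation of $U_q(\asl_2)$.

The proof uses no free field realization. We write the trace as a pairing of two twisted cyclic functionals and move both weights to infinity along a translation of the affine Weyl group. In the limit the functionals become elliptic weight functions, the imaginary roots produce elliptic gamma functions, and the pairing becomes a contour integral.
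\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Etingof-Schiffmann-Varchenko showed in \cite{ESV} that normalized traces of intertwiners for a quantum affine algebra $U_q(\ag)$ solve the $q$-KZB equations and three other systems of difference equations. For $\fg = \sl_2$, Felder-Tarasov-Varchenko had solved the $q$-KZB equations in \cite{FTV} by integrals of elliptic gamma functions against two theta functions with different nomes. The traces were conjectured to agree with these integrals in \cite{EV, ESV}. Moreover, \cite[Section 4, Remark 1]{ESV} predicts an integral representation for every $\fg$, to be derived from a free field realization. Sun carried out this program in \cite{Sun} for the three-dimensional representation of $U_q(\asl_2)$.

In this paper we prove an integral representation for every simple Lie algebra $\fg$ and every finite-dimensional $U_q(\ag)$-module $V$. Two ingredients of the argument for $\sl_2$ are missing in this generality: an explicit $q$-Wakimoto module, and a known integral with which to compare the trace. We therefore derive the integrand from the definition of the trace. The rest of the introduction describes the objects involved, states the results, and places them in context.

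\subsection{Trace functions for $U_q(\ag)$}

Let $\ag$ be the untwisted affinization of $\fg$, with simple roots $\alpha_0, \ldots, \alpha_r$, null root $\delta$ and Weyl vector $\rho$. Short roots have square length $2$, and $q_i = q^{(\alpha_i, \alpha_i)/2}$. We fix a transcendental number $q$ with $|q| \neq 1$ and a finite-dimensional $U_q(\ag)$-module $V$ of type $1$. For affine weights $\lambda, \mu$ and $\gamma$ in the affine root lattice, put
\[
x^\gamma = q^{-2(\lambda, \gamma)}, \qquad y^\gamma = q^{-2(\mu, \gamma)}, \qquad x_i = x^{\alpha_i}, \qquad y_i = y^{\alpha_i}, \qquad \tau = x^\delta, \qquad p = y^\delta.
\]
We use $x = (x_1, \ldots, x_r)$, $\tau$, $y = (y_1, \ldots, y_r)$ and $p$ as coordinates. In \cite{Sun} the nomes $\tau$ and $p$ are written $q^{-2\omega}$ and $q^{-2k}$.

Let $M$ be the Verma module of generic highest weight $\mu - \rho$, with highest weight vector $\mathbf{1}$. For $v \in V[0]$ there is a unique intertwiner $\Phi^v: M \to M \hotimes V$ with $\Phi^v \mathbf{1} = \mathbf{1} \otimes v + (\text{l.o.t.})$. The \textit{normalized trace function} $\sF$, with values in $\operatorname{End} V[0]$, is defined by
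\begin{equation} \label{eq:trace}
\Tr|_M\big(\Phi^v q^{2\lambda}\big) = \frac{q^{2(\lambda, \mu - \rho)}}{D}\, \sF v, \qquad D = \prod_{\gamma > 0} (1 - x^\gamma)^{\mult \gamma}.
\end{equation}
It is a formal power series in $\tau$ whose coefficients are rational in $x$, $y$ and $p$.

\subsection{Phase functions and weight functions}

We write $(u; \tau) = \prod_{d \geq 0}(1 - u\tau^d)$ and $(u; \tau, p) = \prod_{d, e \geq 0}(1 - u \tau^d p^e)$, and set
\[
\theta(u; \tau) = (u; \tau)(\tau/u; \tau), \qquad \Gamma(u) = \frac{(\tau p/u; \tau, p)}{(u; \tau, p)}, \qquad \Omega_a(u) = \frac{\Gamma(ua)}{\Gamma(u/a)}.
\]
For $1 \leq i \leq r$, let $X_i(t)$ and $Y_i(t)$ be the raising and lowering Drinfeld currents, and let
\[
\vp_i(t) = \exp \sum_{n > 0} \vp_{i, n} t^n, \qquad \psi_i(t) = \exp \sum_{n > 0} \psi_{i, n} t^{-n}
\]
be the Cartan currents, normalized as in Section \ref{sec:currents}. On $V$ the Cartan currents are commuting rational functions. There is also a finite non-empty multiset $Z \subset \CC^\times$ such that $\prod_{z \in Z}(1 - z/t)$ annihilates all $X_i(t)$ and $Y_i(t)$ on $V$. Let $B(n)$ be the invertible $r \times r$ matrix with entries $B_{ij}(n) = (q^{n(\alpha_i, \alpha_j)} - q^{-n(\alpha_i, \alpha_j)})/n$, and define commuting operators on $V$ by
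\begin{gather*}
G = \exp \sum_{n > 0} \sum_{i, j} \frac{\tau^n\, (B(n)^{-1})_{ij}\, \vp_{i, n} \psi_{j, n}}{(1 - \tau^n)(1 - p^n)}, \\
\Omega_i^V(t) = (q_i^{-1} - q_i) \frac{(p q_i^2; \tau, p)}{(p q_i^{-2}; \tau, p)} \prod_{d, e \geq 0} \frac{\vp_i(\tau^{d + 1} p^{e + 1} t)}{\psi_i(\tau^{-d} p^{-e} t)}.
\end{gather*}
An eigenvalue $\prod (1 - a/t)/(1 - a'/t)$ of $\psi_i(t)$ gives the eigenvalue $\prod \Gamma(a/t)/\Gamma(a'/t)$ of the double product.

Let $\bi = (i_1, \ldots, i_m)$ be a word in $\{1, \ldots, r\}$, and let $\beta = \sum_a \alpha_{i_a}$ be its \textit{content}. We attach a variable $t_a$ to the $a$-th letter and write
\[
\bt = (t_1, \ldots, t_m), \qquad b_{ac} = (\alpha_{i_a}, \alpha_{i_c}), \qquad u_{ac} = t_a/t_c.
\]
A family of functions indexed by words is \textit{symmetric} if it is invariant under simultaneous permutations of letters and variables.

Define Laurent series $w_\bi(\bt): V[-\beta] \to V[0]$ and $w^\vee_\bi(\bt): V[0] \to V[-\beta]$ by $w_\emptyset = w_\emptyset^\vee = 1$ and the following recursions, in which $b_a = (\alpha_i, \alpha_{i_a})$ and $K_i$ is the Cartan generator:
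\begin{align}
x_i\, w_{\bi i}(\bt, s/\tau) - w_{i \bi}(s, \bt) K_i &= w_\bi(\bt) \prod_a \frac{(q^{b_a} s/t_a; \tau)}{(q^{-b_a} s/t_a; \tau)} \prod_{d \geq 1} \vp_i(\tau^d s) \cdot X_i(s), \label{eq:rec}\\
w^\vee_{i \bi}(s, \bt) - y_i^{-1} K_i^{-1} w^\vee_{\bi i}(\bt, s/p) &= Y_i(s) \prod_{d \geq 1} \psi_i(p^{-d} s) \prod_a \frac{(p q^{-b_a} t_a/s; p)}{(p q^{b_a} t_a/s; p)} \cdot w^\vee_\bi(\bt). \label{eq:rec-dual}
\end{align}
Lemma \ref{lem:conv} solves these recursions in $m$ elementary steps. The series $w_\bi$ depend only on $(x, \tau)$, and the series $w^\vee_\bi$ only on $(y, p)$.

\subsection{Statement of the main results}

In the next two theorems $x$ and $y$ are generic and $\tau, p$ are sufficiently small. The first theorem shows that the recursions define theta functions.

\begin{thm} \label{thm:weight}
\begin{itemize}
\item[(a)] The series $w_\bi$ and $w_\bi^\vee$ converge for $1 \ll |t_1| \ll \cdots \ll |t_m| \ll |\tau|^{-1}, |p|^{-1}$. The functions
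\[
R_\bi = w_\bi \prod_{a < c} q^{b_{ac}} \frac{(q^{-b_{ac}} u_{ac}; \tau)(\tau q^{-b_{ac}} u_{ca}; \tau)}{\theta(u_{ac}; \tau)}, \qquad
R^\vee_\bi = w^\vee_\bi \prod_{a < c} \frac{(q^{b_{ac}} u_{ac}; p)(p q^{b_{ac}} u_{ca}; p)}{\theta(u_{ac}; p)}
\]
are symmetric and extend meromorphically to $(\CC^\times)^m$. The shift $t_a \mapsto \tau t_a$ multiplies $R_\bi$ by $x_{i_a} q^{(\alpha_{i_a}, \beta)}$, and the poles of $R_\bi$ lie on $t_a \in Z \tau^\ZZ$ and $u_{ac} \in \tau^\ZZ$. The same holds for $R^\vee_\bi$ with $(x_i, \tau)$ replaced by $(y_i^{-1}, p)$.

\item[(b)] There are meromorphic functions $W^\vee_\bi$ on $(\CC^\times)^m$, with poles only on $t_a \in Z p^\ZZ$ and with constant multipliers under the shifts $t_a \mapsto p t_a$, such that
\begin{equation} \label{eq:present}
R^\vee_\bi = \sum_{\sigma \in S_m} \sigma \Big( W^\vee_{\bi} \prod_{a < c} \frac{\theta(q^{b_{ac}} u_{ac}; p)}{\theta(u_{ac}; p)} \Big),
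\end{equation}
where $\sigma$ permutes letters and variables simultaneously.
\end{itemize}
\end{thm}

The \textit{elliptic weight functions} are any $W^\vee_\bi$ as in (b), together with
\begin{equation} \label{eq:W}
W_\bi = R_\bi \prod_{a < c} q^{-b_{ac}} \frac{\theta(u_{ac}; \tau)}{\theta(q^{b_{ac}} u_{ac}; \tau)} = w_\bi \prod_{a < c} \frac{(q^{-b_{ac}} u_{ac}; \tau)}{(q^{b_{ac}} u_{ac}; \tau)}.
\end{equation}
Let $\BB(x, \tau)$ be the infinite product of rank one dynamical Weyl group operators on $V[0]$ defined in (\ref{eq:B}). It has one explicit factor for each root $\alpha + n \delta$ with $\alpha > 0$ and $n \geq 0$. Our main result is the following.

\begin{thm} \label{thm:main}
For every $\fg$ and $V$, the trace function converges and equals $\sF = \BB(x, \tau)^{-1}\, I\, \BB(y, p)$, where
\begin{equation} \label{eq:main}
I = \sum_{\bi} \oint_{\cC} \prod_{a} \frac{dt_a}{2\pi i t_a} \prod_{a < c} \Omega_{q^{-b_{ac}}}(t_a/t_c) \cdot W_\bi(\bt)\; G \prod_a \Omega^V_{i_a}(t_a)\; W^\vee_\bi(\bt).
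\end{equation}
The sum is over the finitely many words with $V[-\beta] \neq 0$, including the empty word. The cycle $\cC$ is the torus $|t_a| = \varrho^a$, where $\varrho$ is large and is fixed before $\tau$ and $p$.
\end{thm}

\begin{remark}
The theorem covers traces with any number of points. A composition of intertwiners valued in $V_1(z_1), \ldots, V_n(z_n)$ is a single intertwiner for $V = V_1(z_1) \otimes \cdots \otimes V_n(z_n)$. Its leading term is given by the fusion operator, which converges for $|z_1| \gg \cdots \gg |z_n|$ and does not depend on $\lambda$ (see \cite{FR} and \cite[Section 4]{Sun2}). Thus (\ref{eq:main}) is an integral formula for all the solutions of the $q$-KZB equations given by the untwisted traces of \cite{ESV, Sun2}.
\end{remark}

\begin{remark}
The functions $W_\bi$ and $R^\vee_\bi$ are canonical. The summands $W^\vee_\bi$ in (\ref{eq:present}) are not unique, and we prove their existence without giving a closed formula. The integral does not depend on their choice. We do not treat traces twisted by a diagram automorphism. We compare our normalization with that of \cite{FV} only in the example of Section \ref{sec:example}.
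\end{remark}

\subsection{Relation to earlier work}

The closest result is \cite[Theorem 5.1]{Sun}, which we recover with all its normalizing factors in Section \ref{sec:example}. Its proof uses the free field realization of \cite{Mat}; traces of screened vertex operators for $U_q(\asl_2)$ had been computed formally in \cite{Kon}. The integrand of (\ref{eq:main}) is modeled on the $\sl_2$ integrand of \cite{FTV, FV}. For $q = 1$, integral solutions of the KZB equations are known in all types by \cite{FV95, KuT}. In genus zero, integral solutions of the $q$-KZ equations were given in \cite{TV} for $\sl_2$ and in \cite{AO} for modules coming from Nakajima varieties. Elliptic weight functions of type A were obtained from vertex operators in \cite{Kon2}.

We use several ideas from earlier work. The functionals of Section \ref{sec:pairing} solve versions of the equation of \cite{ABRR}. The argument of Section \ref{sec:weyl} adapts the Weyl group symmetry of traces from \cite{EV2}. Passing to a limit along translations is suggested by Arkhipov's construction of Wakimoto modules from twisted Verma modules in \cite{Ark}. The description of weight functions by Drinfeld currents goes back to \cite{EF, EKP}, and that of the pairing by symmetrization to \cite{FO, Enr}.

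\subsection{Outline of method and organization}

In Section \ref{sec:pairing} we write $\sF$ as a sum over dual bases of the two halves of $U_q(\ag)$. In Section \ref{sec:weyl} we show that $\sF$ is covariant under the affine Weyl group. In Section \ref{sec:currents} we apply a long translation and pass to the limit. Half of the real roots then drop out, and the coproduct becomes the Drinfeld coproduct. In Section \ref{sec:weight} we show that the limiting functionals are theta functions. In Section \ref{sec:integral} we convert the sum over dual bases into an integral and finish the proofs. Section \ref{sec:example} treats the three-dimensional representation of $U_q(\asl_2)$.

\section{The trace function as a pairing} \label{sec:pairing}

In this section we separate the dependence of $\sF$ on $\lambda$ from its dependence on $\mu$, and we estimate the two resulting factors.

\subsection{Conventions}

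The algebra $U_q(\ag)$ has generators $e_i, f_i, K_i^{\pm 1}$ for $0 \leq i \leq r$, with $[e_i, f_j] = \delta_{ij} (K_i - K_i^{-1})/(q_i - q_i^{-1})$. As in \cite{Jan, Sun}, the coproduct is
\[
\Delta(e_i) = e_i \otimes 1 + K_i \otimes e_i, \qquad \Delta(f_i) = f_i \otimes K_i^{-1} + 1 \otimes f_i.
\]
Let $U^+$ and $U^-$ be generated by the $e_i$ and by the $f_i$, and let $U_i$ be generated by $e_i, f_i, K_i^{\pm 1}$. An element of $U^\pm$ of weight $\pm\gamma$ is said to have \textit{root} $\gamma$. For such an element $a$ we write $x^a = x^\gamma$ and $y^a = y^\gamma$. If $\gamma = \bar{\gamma} + n \delta$ with $\bar{\gamma}$ in the root lattice $Q$ of $\fg$, we put $\deg \gamma = n$. We use Sweedler notation, and we denote an element and its action on $V$ by the same letter.

We use the Hopf pairing of \cite[Chapter 6]{Jan}, which is non-degenerate on $U^- \times U^+$. It satisfies
\[
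(f_i, e_j) = \frac{\delta_{ij}}{q_i^{-1} - q_i}, \qquad (ff', e) = (f \otimes f', \Delta e), \qquad (f, e K_i) = (f, e)
\]
for $f, f' \in U^-$ and $e \in U^+$. Let $\Theta = \sum_\pi \pi \otimes \pi^*$ be its canonical element, where $\{\pi\}$ and $\{\pi^*\}$ are dual homogeneous bases of $U^-$ and $U^+$.

\subsection{Two cyclic functionals}

Identify $M$ with $U^-$. Each $\eta \in U^- \otimes V$ defines a $U^-$-linear map $\Phi_\eta: U^- \to U^- \otimes V$ by $f \mapsto \Delta(f) \eta$. Let $\mathsf{x}$ be the operator $f \mapsto x^f f$ on $U^-$. For $g \in U^-$ of root $\gamma$, define $\cT(g): V[\bar{\gamma}] \to V[0]$ by
\[
\cT(g) v = D \cdot \Tr|_{U^-}(\Phi_{g \otimes v}\, \mathsf{x}).
\]
For $e \in U^+$ of root $\gamma$, define $\cU(e): V[0] \to V[\bar{\gamma}]$ by
\[
\Phi^v \mathbf{1} = \sum_\pi \pi \otimes \cU(\pi^*) v.
\]
The functional $\cT$ depends only on $\lambda$, and $\cU$ depends only on $\mu$. Since $\Phi^v = \Phi_\eta$ for $\eta = \Phi^v \mathbf{1}$, we have
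\begin{equation} \label{eq:pair}
\sF = \sum_\pi \cT(\pi)\, \cU(\pi^*).
\end{equation}

\begin{prop} \label{prop:cyc}
We have $\cT(1) = \cU(1) = 1$. For homogeneous $f, g \in U^-$ and $a, e \in U^+$, we have
\begin{equation} \label{eq:cyc}
\cT(gf) = x^f \sum \cT(f_{(1)} g)\, f_{(2)}, \qquad \cU(ae) = \sum y^{a_{(2)}}\, a_{(1)}\, \cU(e a_{(2)}).
\end{equation}
\end{prop}
\begin{proof}
For $v \in V[0]$ the diagonal part of $\Phi_{1 \otimes v}$ is $f \mapsto f \otimes v$, so $\cT(1) = 1$. Let $\mathsf{r}_f$ be right multiplication by $f$ on $U^-$. Then $\Phi_{gf \otimes v} = (\mathsf{r}_f \otimes 1) \Phi_{g \otimes v}$ and $\Phi_{\Delta(f)(g \otimes v)} = \Phi_{g \otimes v} \mathsf{r}_f$. The first identity follows from $\mathsf{x} \mathsf{r}_f = x^f \mathsf{r}_f \mathsf{x}$ and cyclicity of the trace.

For the second, let $e$ have root $\gamma$. By \cite[6.15, 6.17]{Jan}, the action of $e_i$ on $M = U^-$ satisfies
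\[
(e_i \cdot g, e) = -q^{(\alpha_i, \mu - \rho - \gamma)} (g, e_i e) + q^{-(\alpha_i, \mu - \rho)} (g, e e_i).
\]
Pairing the equation $\Delta(e_i) \Phi^v \mathbf{1} = 0$ with $e$ gives $\cU(e_i e) = e_i\, \cU(e) + y_i K_i\, \cU(e e_i)$. This is the claim for $a = e_i$, and the claim is multiplicative in $a$.
\end{proof}

Take $g = e = 1$ in (\ref{eq:cyc}), and let $f$ and $a$ have root $\gamma \neq 0$. We obtain
\begin{equation} \label{eq:abrr}
(1 - q^{-(\gamma, \gamma)} x^\gamma)\, \cT(f) = x^\gamma {\sum}' \cT(f_{(1)}) f_{(2)}, \qquad (1 - q^{(\gamma, \gamma)} y^\gamma)\, \cU(a) = {\sum}' y^{a_{(2)}} a_{(1)}\, \cU(a_{(2)}),
\end{equation}
where the primed sums run over the terms in which $f_{(1)}$, respectively $a_{(2)}$, has root smaller than $\gamma$. Hence $\cT$ and $\cU$ are rational functions.

\subsection{Estimates}

For $w$ in the affine Weyl group, a superscript $w$ denotes the substitution $x^\gamma \mapsto x^{w\gamma}$, $y^\gamma \mapsto y^{w\gamma}$, followed by expansion in $\tau$ and $p$ over $\CC(x, y)$. The symbol $O(\cdot)$ refers to these formal expansions. For an element $a$ of root $\gamma$, put $\nu_w(a) = \deg(w\gamma)$.

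\begin{lemma} \label{lem:est}
We have $\cT^w(g) = O(\tau^{\max(0, \nu_w(g))})$ and $\cU^w(ea) = O(p^{-\nu_w(a)})$. In particular $\cU^w(e) = O(1)$.
\end{lemma}
\begin{proof}
For $\gamma \neq 0$ and a constant $c \neq 0$, the function $x^{w\gamma}/(1 - c x^{w\gamma})$ has order $\max(0, \deg w\gamma)$ in $\tau$. Induction in (\ref{eq:abrr}) gives the first estimate. The same induction shows that $(y^e \cU(e))^w = O(p^{\max(0, \nu_w(e))})$, and therefore $\cU^w(e) = O(1)$. The term of (\ref{eq:cyc}) with $a_{(2)} = a$ is a non-zero constant times $y^a \cU(ea)$. Induction on the root of $a$ then gives $(y^a \cU(ea))^w = O(1)$.
\end{proof}

Only finitely many classical roots $\bar{\gamma}$ occur in (\ref{eq:pair}), because $V$ has finitely many weights. By Lemma \ref{lem:est}, the series $\sF^w = \sum_\pi \cT^w(\pi) \cU^w(\pi^*)$ therefore converges in $\CC(x, y)[[\tau, p]]$ for every $w$.

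\section{Covariance under the affine Weyl group} \label{sec:weyl}

In this section we relate the series $\sF^w$ for different $w$. The point requiring care is that these series are expanded in different directions, so we first prove an identity between rational functions.

\subsection{Rank one operators}

Let $A_i(z)$ be the operator on $V[0]$ which acts on the vectors generating a $(2j + 1)$-dimensional irreducible $U_i$-module by the scalar
\[
\prod_{l = 1}^j \frac{z - q_i^{2l}}{1 - z q_i^{2l}}.
\]
Then $A_i(0)$ is the restriction to $V[0]$ of Lusztig's operator $T_i = T''_{i, 1}$. We use two facts about $U_q(\sl_2)$.

\begin{itemize}
\item[(R1)] Let $n$ be a large integer, let $\mathbf{1}$ generate the $U_i$-Verma module of highest weight $n - 1$, and let $\Phi$ be the $U_i$-intertwiner with leading term $v \in V[0]$. Then $\Phi(f_i^n \mathbf{1}) = f_i^n \mathbf{1} \otimes A_i(q_i^{-2n}) v + (\text{l.o.t.})$. This is the formula of \cite{EV2} for the dynamical Weyl group on a zero weight space.

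\item[(R2)] Let $P$ be a finite-dimensional $U_i$-module graded by affine weights, and let $\Phi: P \to P \otimes V$ be a $U_i$-intertwiner preserving classical weights. Then $\chi(\lambda) = \Tr|_P(\Phi q^{2\lambda})$ satisfies $\chi(s_i \lambda) = A_i(x_i) \chi(\lambda)$. Indeed, by \cite{EK} the component of $\chi$ of spin $j$ is $x_i^{-j/2} \prod_{l = 1}^j (1 - x_i q_i^{2l})$ times an $s_i$-invariant function.
\end{itemize}

\subsection{The reflection identity}

\begin{prop} \label{prop:weyl}
For all $w$ and $0 \leq i \leq r$, we have $\sF^{w s_i} A_i(y^{w \alpha_i}) = A_i(x^{w \alpha_i})\, \sF^w$.
\end{prop}
\begin{proof}
Let $\kappa$ be a class in the affine root lattice modulo $\ZZ \alpha_i$. Let $\sF_\kappa(\lambda, \mu)$ be the part of (\ref{eq:pair}) in which the root of $\pi$ lies in $\kappa$. This is a finite sum, hence a rational function. It suffices to prove
\begin{equation} \label{eq:class}
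\sF_\kappa(s_i \lambda, s_i \mu) A_i(y_i) = A_i(x_i) \sF_\kappa(\lambda, \mu),
\end{equation}
since we may then substitute $w$ and sum over $\kappa$.

Let $\mu$ be generic subject to $\langle \mu, \alpha_i^\vee \rangle = n$, where $n$ is a large integer. By (\ref{eq:abrr}), the intertwiners exist and are unique at both $\mu$ and $s_i \mu$. Let $\eta$ be the part of $\Phi^v \mathbf{1}$ with roots in $\kappa$. Then $\Delta(e_i) \eta = 0$, so $\Phi_\eta$ commutes with $U_i$.

Let $M' \subset M$ be the Verma submodule generated by $f_i^n \mathbf{1}$, whose highest weight is $s_i \mu - \rho$. The quotient $M/M'$ is locally finite over $U_i$. The vector $\Delta(f_i^n) \eta$ is killed by $e_i$ and has negative $U_i$-weight, so it vanishes in $(M/M') \otimes V$. Thus $\Phi_\eta$ preserves $M'$ for every class $\kappa$, and so does $\Phi^v$. By (R1), the restriction of $\Phi^v$ to $M'$ has leading term $A_i(y_i) v$. The trace of $\Phi_\eta q^{2\lambda}$ on $M/M'$ is therefore
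\[
\frac{q^{2(\lambda, \mu)}}{q^{2(\lambda, \rho)} D} \Big( \sF_\kappa(\lambda, \mu) - x_i^n\, \sF_\kappa(\lambda, s_i \mu) A_i(y_i) \Big) v,
\]
regarded as an element of $q^{2(\lambda, \mu - \rho)} V[0] \otimes \CC(x_i)[[x_j : j \neq i]]$.

The module $M/M'$ is a direct sum of finite-dimensional $U_i$-modules, one for each class of weights modulo $\alpha_i$. Hence (R2) applies to this trace. The denominator $q^{2(\lambda, \rho)} D$ changes sign under $s_i$, and $q^{2(s_i \lambda, \mu)} = x_i^n q^{2(\lambda, \mu)}$. We obtain
\[
\sF_\kappa(s_i \lambda, s_i \mu) A_i(y_i) - A_i(x_i) \sF_\kappa(\lambda, \mu) = x_i^n \Big( \sF_\kappa(s_i \lambda, \mu) - A_i(x_i) \sF_\kappa(\lambda, s_i \mu) A_i(y_i) \Big).
\]
Apart from $x_i^n$, both sides are fixed rational functions evaluated at $y_i = q_i^{-2n}$. Their degrees in $x_i$ are bounded independently of $n$. So the left side vanishes for all large $n$, and hence identically. This proves (\ref{eq:class}).
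\end{proof}

\subsection{Translations}

Let $\st$ be the translation by $2\rho^\vee$, the sum of the positive coroots of $\fg$. Thus $\st(\beta) = \beta - 2 \hgt(\beta) \delta$ for $\beta \in Q$. Fix a reduced word $\st = s_{j_1} \cdots s_{j_\ell}$, and let $L = T_{j_1} \cdots T_{j_\ell}$ act on $V$. Put
\[
A(x, \tau) = A_{j_1}(x^{\gamma_1}) \cdots A_{j_\ell}(x^{\gamma_\ell}), \qquad \gamma_k = s_{j_\ell} \cdots s_{j_{k + 1}} \alpha_{j_k}.
\]
The $\gamma_k$ are the roots $\alpha + n \delta$ with $\alpha > 0$ and $0 \leq n < 2 \hgt \alpha$. The substitution $\st^{-N}$ multiplies each of $x_1, \ldots, x_r$ by $\tau^{2N}$, so $A(\tau^{2N} x, \tau) = L + O(\tau^{2N})$ on $V[0]$. Hence the limit
\begin{equation} \label{eq:B}
\BB(x, \tau) = \lim_{N \to \infty} L^{-N} A(\tau^{2N - 2} x, \tau) \cdots A(\tau^2 x, \tau) A(x, \tau)
\end{equation}
exists and is invertible. This holds both as a formal series and, for generic $x$, as a holomorphic function of small $\tau$. Iterating Proposition \ref{prop:weyl} gives
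\begin{equation} \label{eq:limit}
\BB(x, \tau)\, \sF\, \BB(y, p)^{-1} = \lim_{N \to \infty} L^{-N}\, \sF^{\st^{-N}} L^N
\end{equation}
in the $(\tau, p)$-adic topology.

\section{Drinfeld currents and the limit along a translation} \label{sec:currents}

In this section we compute the right side of (\ref{eq:limit}). The algebras $U^\pm$ embed in the level zero quotient of $U_q(\ag)$, and $V$ is a module over this quotient, so we work there.

\subsection{The loop presentation}

Let $x^\pm_{i, n}$ and $h_{i, n}$ be the Drinfeld generators, identified with elements of $U_q(\ag)$ as in \cite{Be}. We set
\[
X_{i, n} = K_i x^+_{i, -n}, \qquad Y_{i, n} = x^-_{i, n} K_i^{-1}, \qquad X_i(t) = \sum_{n \in \ZZ} X_{i, n} t^n, \qquad Y_i(t) = \sum_{n \in \ZZ} Y_{i, n} t^{-n}.
\]
For $n > 0$ we set $\vp_{i, n} = -(q_i - q_i^{-1}) h_{i, -n}$ and $\psi_{i, n} = (q_i - q_i^{-1}) h_{i, n}$. For $n > 0$, the elements $X_{i, n} \in U^-$ and $Y_{i, n} \in U^+$ have root $n \delta - \alpha_i$, and the elements $\vp_{i, n} \in U^-$ and $\psi_{i, n} \in U^+$ have root $n \delta$. We assign the root $n\delta - \alpha_i$ to $X_{i, n}$ and $Y_{i, n}$ for all $n \in \ZZ$.

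Write $\vp_i^{[k]}$ and $\psi_i^{[k]}$ for the coefficients of $t^k$ in $\vp_i(t)$ and of $t^{-k}$ in $\psi_i(t)$. Let $\cX$ and $\cY$ be the algebras generated by the $X_{i, n}$ and by the $Y_{i, n}$. Let $T = T_{j_1} \cdots T_{j_\ell}$ be the braid group automorphism attached to $\st$; on $V$ it is conjugation by $L$. We use the following standard results.

\begin{itemize}
\item[(D1)] (Relations, \cite{Be}.) The $\vp_{i, n}$ and $\psi_{i, n}$ commute and are fixed by $T$. We have $T X_{i, n} = X_{i, n + 2}$ and $T Y_{i, n} = Y_{i, n + 2}$. With $b = (\alpha_i, \alpha_j)$, we have
\begin{align*}
(s - q^b t) X_i(s) X_j(t) &= (q^b s - t) X_j(t) X_i(s), & [\vp_{i, n}, X_j(t)] &= -B_{ij}(n) t^{-n} X_j(t),\\
(q^b s - t) Y_i(s) Y_j(t) &= (s - q^b t) Y_j(t) Y_i(s), & [\psi_{i, n}, Y_j(t)] &= -B_{ij}(n) t^{n} Y_j(t).
\end{align*}

\item[(D2)] (Coproduct, \cite{Dam, KhT}; see also \cite{EKP}.) For $n > 0$, we have
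\begin{align*}
\Delta X_{i, n} &\equiv X_{i, n} \otimes K_i + \sum_{k = 0}^{n - 1} \vp_i^{[k]} \otimes X_{i, n - k}, & \Delta \vp_{i, n} &\equiv \vp_{i, n} \otimes 1 + 1 \otimes \vp_{i, n},\\
\Delta Y_{i, n} &\equiv K_i^{-1} \otimes Y_{i, n} + \sum_{k = 0}^{n - 1} Y_{i, n - k} \otimes \psi_i^{[k]}, & \Delta \psi_{i, n} &\equiv \psi_{i, n} \otimes 1 + 1 \otimes \psi_{i, n}.
\end{align*}
In the first line we omit terms whose first factor has root in $(Q_+ \setminus 0) + \ZZ_{\geq 0} \delta$. In the second line we omit terms whose second factor has root in this set.

\item[(D3)] (Factorization, \cite{Be2, Dam}.) Extend $j_1, \ldots, j_\ell$ periodically. The root vectors $f_{(k)} = T_{j_1} \cdots T_{j_{k - 1}} f_{j_k}$ and $e_{(k)} = T_{j_1} \cdots T_{j_{k - 1}} e_{j_k}$ for $k \geq 1$ lie in $\cX$ and $\cY$. Their roots run over $n \delta - \alpha$ with $\alpha > 0$ and $n \geq 1$. Their ordered monomials are bases of two subalgebras, which contain the $X_{i, n}$, respectively the $Y_{i, n}$, with $n \geq 1$. We have
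\[
\Theta = \Theta_{\mathrm{re}}\, \Theta_{\mathrm{im}} \cdots \Theta_2 \Theta_1, \qquad \Theta_{\mathrm{im}} = \exp \sum_{n > 0} \sum_{i, j} (B(n)^{-1})_{ij}\, \vp_{i, n} \otimes \psi_{j, n}.
\]
Here $\Theta_k$ is a $q$-exponential of $f_{(k)} \otimes e_{(k)}$, and $\Theta_{k + \ell} = (T \otimes T) \Theta_k$. The factor $\Theta_{\mathrm{re}}$ is the analogous product over the roots $\alpha + n \delta$ with $\alpha > 0$ and $n \geq 0$. Finally, $(X_{i, n}, Y_{i, n}) = (q_i^{-1} - q_i)^{-1}$.
\end{itemize}

Use $T^{-1}$ to define $f_{(k)}$, $e_{(k)}$ and $\Theta_k$ for all $k \in \ZZ$. The root of $f_{(k)}$ then has positive degree exactly when $k \geq 1$. By (D3), the value $(T^N f, T^N e)$ is independent of large $N$ for $f \in \cX$ and $e \in \cY$. This defines a non-degenerate pairing of $\cX$ with $\cY$. We write
\[
\cdots \Theta_1 \Theta_0 \Theta_{-1} \cdots = \sum_\xi \xi \otimes \xi^*, \qquad \Theta_{\mathrm{im}} = \sum_h h \otimes h^*
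\]
as sums of ordered monomials. The $\xi$ and $\xi^*$ are dual bases of $\cX$ and $\cY$. Let $\xi_-$ be the product of the factors of $\xi$ with $k \leq 0$; these stand at the right end of both $\xi$ and $\xi^*$.

\subsection{The limiting functionals}

Let $g$ lie in the algebra generated by $\cX$ and the $\vp_{i, n}$, and let $e$ lie in the algebra generated by $\cY$ and the $\psi_{i, n}$. For large $N$, put
\[
\cT_N(g) = L^{-N} \cT^{\st^{-N}}(T^N g) L^N, \qquad \cU_N(e) = L^{-N} \cU^{\st^{-N}}(T^N e) L^N.
\]
Write $X_\bi(\bt) = X_{i_1}(t_1) \cdots X_{i_m}(t_m)$ and $Y_\bi(\bt) = Y_{i_1}(t_1) \cdots Y_{i_m}(t_m)$.

\begin{prop} \label{prop:limit}
The limits $\cT_\infty = \lim \cT_N$ and $\cU_\infty = \lim \cU_N$ exist. The series $w_\bi = \cT_\infty(X_\bi(\bt))$ and $w_\bi^\vee = \cU_\infty(Y_\bi(\bt))$ satisfy (\ref{eq:rec}) and (\ref{eq:rec-dual}). For monomials $h$ in the $\vp_{i, n}$ and $h^*$ in the $\psi_{i, n}$, we have
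\[
\cT_\infty(h X_\bi(\bt)) = w_\bi(\bt)\, h(\bt), \qquad \cU_\infty(h^* Y_\bi(\bt)) = h^*(\bt)\, w^\vee_\bi(\bt),
\]
where $h(\bt)$ and $h^*(\bt)$ are obtained by the substitutions
\begin{equation} \label{eq:subst}
\vp_{i, n} \mapsto \frac{\tau^n \vp_{i, n} - \sum_a B_{i i_a}(n) t_a^{-n}}{1 - \tau^n}, \qquad \psi_{i, n} \mapsto \frac{\psi_{i, n} + p^n \sum_a B_{i i_a}(n) t_a^n}{1 - p^n}.
\end{equation}
\end{prop}
\begin{proof}
For $w = \st^{-N}$, an element of root $\beta + n \delta$ has $\nu_w = n + 2N \hgt \beta$. Thus $\nu_w(T^N g) = \deg g$, while the factors omitted in (D2) have $\nu_w \geq 2N$. Insert (D2) into (\ref{eq:cyc}) and apply Lemma \ref{lem:est}. For fixed $g$, $e$, $i$ and $n$, there is a constant $C$ such that, up to errors $O(\tau^{2N - C})$ and $O(p^{2N - C})$,
\begin{align}
\cT_N(g X_{i, n}) &= x_i^{-1} \tau^n \Big( \cT_N(X_{i, n} g) K_i + \sum_{k = 0}^{2N + n - 1} \cT_N(\vp_i^{[k]} g) X_{i, n - k} \Big), \label{eq:TX}\\
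\cT_N(g \vp_{i, n}) &= \tau^n \big( \cT_N(\vp_{i, n} g) + \cT_N(g) \vp_{i, n} \big), \label{eq:Tphi}\\
\cU_N(Y_{i, n} e) &= y_i^{-1} p^n K_i^{-1} \cU_N(e Y_{i, n}) + \sum_{k = 0}^{2N + n - 1} p^k Y_{i, n - k}\, \cU_N(e \psi_i^{[k]}), \label{eq:UY}\\
\cU_N(\psi_{i, n} e) &= \psi_{i, n}\, \cU_N(e) + p^n \cU_N(e \psi_{i, n}). \label{eq:Upsi}
\end{align}
By Lemma \ref{lem:est}, the $k$-th terms of the two sums have order at least $k - C$, uniformly in $N$.

We show that $\cT_N(hg)$ converges when $g$ is a product of $m$ generators $X_{i, n}$, by induction on $m$. Let $g$ have root $J \delta - \beta$. Applying (\ref{eq:TX}) $m$ times rotates $g$ back to itself. This expresses $(1 - x^{-\beta} q^{-(\beta, \beta)} \tau^J) \cT_N(g)$ through values on elements with $m - 1$ generators $X_{i, n}$. The scalar factor is non-zero for $m > 0$, so $\cT_N(g)$ converges. Next, (\ref{eq:Tphi}) gives
\[
(1 - \tau^n) \cT_N(\vp_{i, n} h g) = \cT_N(h [\vp_{i, n}, g]) + \tau^n \cT_N(hg) \vp_{i, n} + O(\tau^{2N - C}).
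\]
By (D1) and induction on the length of $h$, the value $\cT_N(hg)$ converges, and its limit is given by (\ref{eq:subst}). The same two steps apply to (\ref{eq:UY}) and (\ref{eq:Upsi}).

Finally, we have
\[
\exp\Big( -\sum_{n > 0} \frac{B_{ij}(n) u^n}{1 - \tau^n} \Big) = \frac{(q^{(\alpha_i, \alpha_j)} u; \tau)}{(q^{-(\alpha_i, \alpha_j)} u; \tau)}.
\]
Substituting (\ref{eq:subst}) into the limits of (\ref{eq:TX}) and (\ref{eq:UY}) therefore gives (\ref{eq:rec}) and (\ref{eq:rec-dual}).
\end{proof}

\subsection{The limit of the trace}

\begin{prop} \label{prop:loop-trace}
As formal series in $\tau$ and $p$, we have
\[
\BB(x, \tau)\, \sF\, \BB(y, p)^{-1} = \sum_{h, \xi} \cT_\infty(h \xi)\, \cU_\infty(h^* \xi^*).
\]
Moreover $\cU_\infty(h^* \xi^*) = O(p^{-\deg \xi_-})$.
\end{prop}
\begin{proof}
Let $w = \st^{-N}$ and $\nu = \nu_w$, and compute $\sF^w$ in the basis of (D3). Write $\pi = \pi_+ \pi_-$ and $\pi^* = \pi_+^* \pi_-^*$, where $\pi_-$ is the product of the $f_{(k)}$ with $k \leq N\ell$. These are exactly the root vectors with $\nu \leq 0$. By Lemma \ref{lem:est}, we have
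\[
\cT^w(\pi)\, \cU^w(\pi^*) = O\big( \tau^{\max(0, \nu(\pi_+) + \nu(\pi_-))}\, p^{-\nu(\pi_-)} \big).
\]
So this term vanishes modulo $(\tau, p)^k$ unless $-\nu(\pi_-) < k$ and $\nu(\pi_+) < 2k$.

Take $N > k$. The roots occurring in $\Theta_{\mathrm{re}}$ have $\nu \geq 2N$, so they do not occur in the surviving terms. Thus $\pi = T^N(h \xi)$, where the factors of $h\xi$ of positive degree have total degree less than $2k$, and those of negative degree have total degree greater than $-k$. The number of factors of $\xi$ is also bounded, since the classical part of its root lies in $-Q_+$ and is a weight of $V$. Hence $h \xi$ ranges over a finite set independent of $N$. The first claim now follows from (\ref{eq:limit}) and Proposition \ref{prop:limit}. The second is the limit of the estimate used above.
\end{proof}

\section{Elliptic weight functions} \label{sec:weight}

In this section we prove Theorem \ref{thm:weight}(a). We first solve the recursions, and then combine them with the quadratic relations between currents.

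\begin{lemma} \label{lem:conv}
The recursion (\ref{eq:rec}) determines $w_\bi$ uniquely. For generic $x$, it is a convergent power series in the variables
\begin{equation} \label{eq:nested}
1/t_1, \quad t_1/t_2, \quad \ldots, \quad t_{m - 1}/t_m, \quad \tau t_m.
\end{equation}
The same holds for (\ref{eq:rec-dual}) and $w^\vee_\bi$, with $(y, p)$ in place of $(x, \tau)$.
\end{lemma}
\begin{proof}
We induct on $m$. Applying (\ref{eq:rec}) $m$ times gives
\begin{equation} \label{eq:rotate}
x^\beta w_\bi(\bt/\tau) - q^{-(\beta, \beta)} w_\bi(\bt) = \sum_{a = 1}^m S_a(\bt).
\end{equation}
Up to a constant, $S_a$ is the right side of (\ref{eq:rec}) with $s = t_a$ and with the remaining variables equal to
\[
(t_{a + 1}, \ldots, t_m, t_1/\tau, \ldots, t_{a - 1}/\tau).
\]

On $V$, the current $X_{i_a}(t_a)$ is a finite linear combination of the series $\sum_{J \in \ZZ} J^k (t_a/z)^J$ with $z \in Z$. In its presence we may fix the ratios $t_c/t_a$ and replace the other factors of $S_a$ by finitely many derivatives at $t_a = z$. After this replacement, the inductive hypothesis shows that these factors are convergent power series in $t_1/t_2, \ldots, t_{m - 1}/t_m$ and $\tau t_m/t_1$. Here we use that $\tau$ is the product of these $m$ variables. In particular, these factors are homogeneous of degree zero in $\bt$.

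Solving (\ref{eq:rotate}) in each degree $J$ therefore replaces $\sum_J J^k (t_a/z)^J$ by
\[
\sum_{J \in \ZZ} \frac{J^k (t_a/z)^J}{x^\beta \tau^{-J} - q^{-(\beta, \beta)}}.
\]
If $x^\beta \neq q^{-(\beta, \beta)}$, this is a convergent power series in $1/t_a$ and $\tau t_a$. Both are monomials in the variables (\ref{eq:nested}), which proves the claim for $w_\bi$.

For $w_\bi^\vee$, the left side of (\ref{eq:rotate}) becomes $w^\vee_\bi(\bt) - y^{-\beta} q^{(\beta, \beta)} w_\bi^\vee(\bt/p)$. The remaining variables in $S_a$ become $(t_{a + 1}, \ldots, t_m, t_1/p, \ldots, t_{a - 1}/p)$, and the denominators become $1 - y^{-\beta} q^{(\beta, \beta)} p^{-J}$ in degree $-J$ with $p^{-J}$ replaced by $p^{J}$. The argument is otherwise unchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weight}(a)]
Convergence is Lemma \ref{lem:conv}. Put
\[
N_b(u) = (q^{-b} u; \tau)(\tau q^{-b}/u; \tau), \qquad \widehat{w}_\bi = w_\bi \prod_{a < c} N_{b_{ac}}(u_{ac}) \prod_a \prod_{z \in Z} \theta(z/t_a; \tau).
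\]
The factors multiplying $w_\bi$ are power series in $\tau$ with Laurent polynomial coefficients. We may therefore multiply identities between formal series by them.

By (D1), the family $w_\bi \prod_{a < c} (t_a - q^{b_{ac}} t_c)$ is skew-symmetric. Hence simultaneous permutations of letters and variables multiply $\widehat{w}_\bi$ by monomials.

The product $\prod_{z \in Z} \theta(z/s; \tau)$ annihilates the right side of (\ref{eq:rec}), and $N_b(\tau/u) = N_b(u)$. Hence $\widehat{w}_{\bi i}(\bt, s/\tau)$ is a monomial times $\widehat{w}_{i \bi}(s, \bt)$. Together with the previous paragraph, this shows that each shift $t_a \mapsto \tau t_a$ multiplies the series $\widehat{w}_\bi$ by a monomial.

For small $\tau \neq 0$, the series $\widehat{w}_\bi$ converges absolutely on a torus, and so on all translates of that torus by $\tau^{\ZZ^m}$. Its domain of convergence is logarithmically convex. Thus $\widehat{w}_\bi$ is holomorphic for $\bt \in (\CC^\times)^m$ and $\tau$ in a disc around $0$.

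Dividing by the theta functions gives the meromorphic continuation of $R_\bi$ and the location of its poles. The skew-symmetry above shows that $R_\bi$ is symmetric. Since $\theta(\tau/u; \tau) = \theta(u; \tau)$, the recursion becomes
\[
x_i R_{\bi i}(\bt, s/\tau) = R_{i \bi}(s, \bt) K_i.
\]
This gives the multiplier, because $K_i$ acts on $V[-\beta]$ by $q^{-(\alpha_i, \beta)}$.

For $R_\bi^\vee$, use the skew-symmetry of $w^\vee_\bi \prod_{a < c} (q^{b_{ac}} t_a - t_c)$ and replace $N_b(u)$ by $(q^b u; p)(p q^b/u; p)$. The resulting series $\widehat{w}^\vee_\bi$ is holomorphic for $\bt \in (\CC^\times)^m$ and $p$ near $0$. The recursion becomes $R^\vee_{i \bi}(s, \bt) = y_i^{-1} K_i^{-1} R^\vee_{\bi i}(\bt, s/p)$.
\end{proof}

\section{Contour integral formula for the trace} \label{sec:integral}

In this section we turn the sum of Proposition \ref{prop:loop-trace} into an integral. Fix $\beta \in Q_+$ of height $m$. All words have content $\beta$, and functions may take matrix values.

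\subsection{The pairing on words}

Let $\cP$ be the space of families $f = (f_\bi)$ of Laurent polynomials in $\bt$. It is a finite module over the ring $\Lambda$ of Laurent polynomials which are symmetric in the variables of each letter. For $f \in \cP$, put
\[
X[f] = \sum_\bi \oint \prod_a \frac{dt_a}{2\pi i t_a} f_\bi(\bt) X_\bi(\bt) \in \cX, \qquad (\Sym f)_\bi = \sum_{\sigma \in S_m} \sigma\Big( f_\bi \prod_{a < c} \zeta_{ac} \Big), \qquad \zeta_{ac} = \frac{1 - q^{b_{ac}} u_{ac}}{1 - u_{ac}}.
\]
Let $c_\beta = \prod_a (q_{i_a}^{-1} - q_{i_a})$.

\begin{lemma} \label{lem:words}
The series $(X[f], Y_\bi(\bt))$ is the expansion of $c_\beta^{-1} (\Sym f)_\bi \prod_{a < c} \zeta_{ac}^{-1}$ in the region $|t_1| \ll \cdots \ll |t_m|$. In particular, $X[f] = 0$ if and only if $\Sym f = 0$.
\end{lemma}
\begin{proof}
Apply a large power of $T$ and use $(X_{i, n} f', e) = (X_{i, n} \otimes f', \Delta e)$ with $e = Y_\bi(\bt)$. The first factor of $\Delta e$ must have classical weight $-\alpha_i$. By (D2), this happens only when one letter $c$ with $i_c = i$ contributes $Y_i(t_c) \otimes \psi_i(t_c)$ and every other letter contributes $K^{-1} \otimes Y$.

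In the first factor, move the elements $K^{-1}$ to the right. In the second, move $\psi_i(t_c)$ to the left, where by (D3) it may be replaced by $1$. By (D1), each letter $a < c$ then contributes the factor
\[
\frac{q^{b_{ac}} t_c - t_a}{t_c - q^{b_{ac}} t_a} = \frac{\zeta_{ca}}{\zeta_{ac}},
\]
expanded in $t_a/t_c$. The formula follows by induction on $m$. The last claim follows because the pairing is non-degenerate.
\end{proof}

Let $A \subset \CC^\times$ be an open annulus centered at $0$, possibly all of $\CC^\times$. Let $\cP_A$ be the space of families of holomorphic functions on $A^m$. We give $\Sym \cP_A$ the topology of locally uniform convergence after multiplication by $\prod_{a < c}(t_a - t_c)$.

\begin{lemma} \label{lem:stein}
\begin{itemize}
\item[(a)] The space $\Sym \cP_A$ is closed; that is, it contains the limit of every convergent sequence of its elements.

\item[(b)] Suppose that $\cC \subset A^m$ and that $\tau$ is small. Then
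\[
\langle \Sym f \rangle = \sum_\bi \oint_\cC \prod_a \frac{dt_a}{2\pi i t_a} w_\bi(\bt) f_\bi(\bt)
\]
is a well-defined continuous linear functional on $\Sym \cP_A$. It depends holomorphically on $\tau$.
\end{itemize}
\end{lemma}
\begin{proof}
The map $\prod_{a < c}(t_a - t_c) \cdot \Sym$ is a $\Lambda$-linear endomorphism of $\cP$. The space $\cP_A$ consists of the sections of the associated coherent analytic sheaf over a product of symmetric powers of $A$, which is a Stein manifold. Analytification is exact. By Cartan's Theorem B, the kernel and the image of this map on $\cP_A$ are therefore generated, over the symmetric holomorphic functions, by its kernel and image on $\cP$. The image is closed because it is the space of sections of a coherent subsheaf; see \cite{GR}. This proves (a).

For $f \in \cP$, the integral in (b) is $\cT_\infty(X[f])$. By Lemma \ref{lem:words} it vanishes if $\Sym f = 0$. Symmetric holomorphic functions are locally uniform limits of elements of $\Lambda$, so the integral vanishes on the whole kernel of $\Sym$ in $\cP_A$. Continuity follows from (a) and the open mapping theorem. Holomorphy in $\tau$ follows from Lemma \ref{lem:conv}.
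\end{proof}

\subsection{Presentation of the dual weight function}

Define the symmetric family
\begin{equation} \label{eq:r}
r_\bi = w^\vee_\bi \prod_{a < c} \zeta_{ac} = R_\bi^\vee \prod_{a \neq c} \frac{(p u_{ac}; p)}{(p q^{b_{ac}} u_{ac}; p)}.
\end{equation}
Fix a monomial $h^*$ and a degree $J$. By the estimate in Proposition \ref{prop:loop-trace}, each coefficient in $p$ of
\[
\sum_{\deg \xi = J} \xi\, \cU_\infty(h^* \xi^*)
\]
is a finite sum, where $\xi$ runs over monomials with classical root $-\beta$. It pairs with $e \in \cY$ of degree $J$ to give the corresponding coefficient of $\cU_\infty(h^* e)$. By Proposition \ref{prop:limit} and Lemma \ref{lem:words}, we obtain, order by order in $p$,
\begin{equation} \label{eq:represent}
\sum_{\deg \xi = J} \xi\, \cU_\infty(h^* \xi^*) = c_\beta X[f], \qquad f \in \cP, \qquad \Sym f = \big( h^*(\bt)\, r \big)_J.
\end{equation}
Here $(\cdot)_J$ denotes the part which is homogeneous of degree $-J$ in $\bt$. In particular, every homogeneous part of every Taylor coefficient of $r$ lies in $\Sym \cP$.

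\begin{proof}[Proof of Theorem \ref{thm:weight}(b)]
Consider the family
\[
\widetilde{r} = R^\vee \prod_{a \neq c} (p u_{ac}; p) \prod_a \prod_{z \in Z} \theta(z/t_a; p).
\]
It is the product of $r$ with an element of $\Lambda[[p]]$. So the homogeneous parts of its Taylor coefficients lie in $\Sym \cP$. Also, $\widetilde{r} \prod_{a < c}(t_a - t_c)$ is a monomial times $\widehat{w}^\vee$, and hence is holomorphic on $(\CC^\times)^m$ for $p$ near $0$. Lemma \ref{lem:stein}(a) gives
\begin{equation} \label{eq:member}
\widetilde{r} \in \Sym \cP_{\CC^\times}.
\end{equation}

Fix a small $p \neq 0$, and let $E = \CC^\times/p^\ZZ$. Let $E^{(\beta)}$ be the product over the letters of the corresponding symmetric powers of $E$. For each word, the multipliers of $R^\vee_\bi$ and of the theta functions in (\ref{eq:present}) prescribe constant multipliers for $W^\vee_\bi$. These define a line bundle on $E^m$. The right side of (\ref{eq:present}) is then a morphism of coherent sheaves on the projective variety $E^{(\beta)}$. Its source is the sum of the direct images of these line bundles, and its target allows simple poles on the diagonals.

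We claim that $R^\vee$ lies locally in the image of this morphism over $(E \setminus Z)^{(\beta)}$. Any $m$ points of $E$ have lifts $t_a$ with $|p|^{1 - 1/m} \leq |u_{ac}| \leq |p|^{1/m - 1}$ for all $a, c$, with equal points having equal lifts. Near such lifts, the projection to $E^{(\beta)}$ is a local isomorphism. Since $p$ is small, the functions $(p u_{ac}; p)$ and $(p q^{\pm b_{ac}} u_{ac}; p)$ are invertible there. So $\theta(q^{b_{ac}} u_{ac}; p)/\theta(u_{ac}; p)$ is a unit times $\zeta_{ac}$, and $\widetilde{r}$ is a symmetric unit times $R^\vee$. The claim thus follows from (\ref{eq:member}).

By GAGA, the morphism and the meromorphic section $R^\vee$ are algebraic. The variety $(E \setminus Z)^{(\beta)}$ is affine, so $R^\vee$ is the image of a section which is regular over it. This section is the required family $W^\vee$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

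Take $\varrho$ large, let $A = \{ \varrho^{1/2} < |t| < \varrho^{m + 1} \}$, and then take $\tau$ and $p$ small. By (\ref{eq:member}), the family $r$ lies in $\Sym \cP_A$ and depends holomorphically on $p$.

\medskip

\noindent \textit{Summing over the real roots.} By (\ref{eq:represent}) and Proposition \ref{prop:limit}, the part of the sum in Proposition \ref{prop:loop-trace} with fixed $\beta$, $h$ and $J = \deg \xi$ is the Taylor series in $(\tau, p)$ of
\begin{equation} \label{eq:term}
c_\beta \big\langle h(\bt) \big( h^*(\bt)\, r \big)_J \big\rangle.
\end{equation}
The sum over $J$ is the Fourier expansion of a holomorphic function under rescaling of $\bt$. It converges locally uniformly, and the result is $c_\beta \langle h(\bt) h^*(\bt) r \rangle$.

\medskip

\noindent \textit{Summing over the imaginary roots.} The matrices $B(n)^{\pm 1}$ and the operators $\vp_{i, n}, \psi_{i, n}$ on $V$ grow at most exponentially in $n$. Hence $\cG(\bt) = \sum_h h(\bt) h^*(\bt)$ converges absolutely and uniformly on $A^m$. By (D3) and (\ref{eq:subst}), its logarithm is
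\[
\sum_{n > 0} \frac{1}{(1 - \tau^n)(1 - p^n)} \Big( \tau^n \sum_{i, j} (B(n)^{-1})_{ij} \vp_{i, n} \psi_{j, n} + \sum_a \big( (\tau p t_a)^n \vp_{i_a, n} - t_a^{-n} \psi_{i_a, n} \big) - p^n \sum_{a, c} B_{i_a i_c}(n) u_{ac}^n \Big).
\]
Exponentiating, and absorbing the terms with $a = c$ into $\Omega^V_{i_a}$, we find
\begin{equation} \label{eq:cG}
c_\beta\, \cG(\bt) = G \prod_a \Omega^V_{i_a}(t_a) \prod_{a \neq c} \frac{(p q^{b_{ac}} u_{ac}; \tau, p)}{(p q^{-b_{ac}} u_{ac}; \tau, p)}.
\end{equation}
By Lemma \ref{lem:stein}(b), the sum of the terms (\ref{eq:term}), taken over $J$ and then over $h$, converges locally uniformly in $(\tau, p)$. So Taylor coefficients may be summed term by term. We conclude that $\BB(x, \tau) \sF \BB(y, p)^{-1}$ is the Taylor series of the holomorphic function
\[
\sum_\beta c_\beta \langle \cG\, r \rangle.
\]
The operators $\BB^{\pm 1}$ are holomorphic near $0$, so $\sF$ converges.

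\medskip

\noindent \textit{Identifying the integrand.} By (\ref{eq:present}) and (\ref{eq:r}), we have $r = \Sym f$ for
\[
f_\bi = W^\vee_\bi \prod_{a < c} \frac{(p q^{-b_{ac}} u_{ca}; p)}{(p q^{b_{ac}} u_{ca}; p)} \in \cP_A.
\]
Since $\cG$ is symmetric, $\langle \cG r \rangle$ is the sum over $\bi$ of the integrals of $w_\bi \cG f_\bi$ over $\cC$. Express $w_\bi$ through $W_\bi$ by (\ref{eq:W}) and insert (\ref{eq:cG}). For a pair $a < c$, with $u = u_{ac}$ and $b = b_{ac}$, the scalar factors multiply to
\[
\frac{(q^b u; \tau)}{(q^{-b} u; \tau)} \cdot \frac{(p q^b u; \tau, p)(p q^b/u; \tau, p)}{(p q^{-b} u; \tau, p)(p q^{-b}/u; \tau, p)} \cdot \frac{(p q^{-b}/u; p)}{(p q^b/u; p)} = \frac{(q^b u; \tau, p)(\tau p q^b/u; \tau, p)}{(q^{-b} u; \tau, p)(\tau p q^{-b}/u; \tau, p)} = \Omega_{q^{-b}}(u).
\]
Thus $\sum_\beta c_\beta \langle \cG r \rangle = I$ for every choice of $W^\vee$. This completes the proof. \qed

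\section{The three-dimensional representation} \label{sec:example}

In this section we specialize Theorem \ref{thm:main} to the case treated in \cite{Sun}. Let $\fg = \sl_2$ and let $V$ be three-dimensional. Choose the spectral parameter so that the currents between $V[0]$ and $V[-\alpha]$ are supported at $t = 1$. Then
\[
\psi(t)|_{V[0]} = \frac{(1 - q^{-2}/t)(1 - q^4/t)}{(1 - q^2/t)(1 - 1/t)}, \qquad \psi(t)|_{V[-\alpha]} = \frac{1 - q^4/t}{1 - 1/t}, \qquad X_{n} Y_{n'}|_{V[0]} = q + q^{-1}.
\]
Only the empty word and the word of length one contribute. Ramanujan's formula
\[
\sum_{J \in \ZZ} \frac{u^J}{1 - a \tau^J} = \frac{(\tau; \tau)^2\, \theta(au; \tau)}{\theta(a; \tau)\, \theta(u; \tau)}
\]
solves the two recursions and gives
\[
W(t) W^\vee(t) = \frac{(q + q^{-1})\, C}{x\, \theta(q^{-2}/x; \tau)\, \theta(q^2/y; p)} \cdot \frac{\theta(q^2 x/t; \tau)}{\theta(1/t; \tau)} \frac{\theta(q^2/(yt); p)}{\theta(1/t; p)},
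\]
where
\[
C = \frac{(\tau q^2; \tau)(\tau q^{-4}; \tau)(\tau; \tau)}{(\tau q^{-2}; \tau)} \cdot \frac{(p q^{-2}; p)(p q^4; p)(p; p)}{(p q^2; p)}.
\]
The phase operators are
\[
G|_{V[0]} = \frac{(\tau q^{-4}; \tau, p)(\tau q^2; \tau, p)^2}{(\tau q^4; \tau, p)(\tau q^{-2}; \tau, p)^2}, \qquad G\, \Omega^V(t)|_{V[-\alpha]} = (q^{-1} - q) \frac{(\tau q^2; \tau, p)(p q^2; \tau, p)}{(\tau q^{-2}; \tau, p)(p q^{-2}; \tau, p)} \frac{\Gamma(q^4/t)}{\Gamma(1/t)}.
\]
Comparing the infinite products shows that the residue of the integrand at $t = 1$ is $-G|_{V[0]}$. So the term of the empty word moves the contour across this pole, and $I$ is a single integral.

Finally, $\BB(y, p) = (y q^{-2}; p)/(y q^2; p)$. With $s = q^2/t$, Theorem \ref{thm:main} becomes
\begin{multline*}
\sF = -\frac{q^2 y\, (q^{-4}; \tau)(\tau; \tau)(p q^4; p)(p; p)}{(x q^{-2}; \tau)(\tau q^{-2}/x; \tau)(y q^2; p)(p q^2/y; p)} \frac{(\tau q^2; \tau, p)^2}{(\tau q^{-2}; \tau, p)^2} \\
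\times \oint \frac{ds}{2\pi i s} \Omega_{q^2}(s) \frac{\theta(sx; \tau)}{\theta(s q^{-2}; \tau)} \frac{\theta(s/y; p)}{\theta(s q^{-2}; p)}.
\end{multline*}
The contour separates the poles $q^2 \tau^d p^e$ from the poles $q^{-2} \tau^{-d} p^{-e}$, where $d, e \geq 0$.

Denote this integral by $\mathcal{I}(x, y)$. It satisfies $y\, \mathcal{I}(x, y) = x\, \mathcal{I}(1/x, 1/y)$, as shown in the proof of \cite[Theorem 8.1]{Sun}. Together with (\ref{eq:trace}), this turns the last formula into \cite[Theorem 5.1]{Sun}.

\end{document}
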